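\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,anysize}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Distributional solutions of the filtration equation.\\ Uniqueness and the role of the sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a distributional solution of $\partial_tu=\Delta\varphi(u)$ is determined by its data when no boundedness, finite energy or time derivative is assumed. The answer depends on the sign. For every continuous nondecreasing $\varphi$, solutions bounded from below satisfy Kato's inequality. This gives uniqueness for the Cauchy problem, for fast diffusion with locally integrable data, and for the Dirichlet problem in the natural weighted class. On the other hand, for $\varphi(u)=|u|^{m-1}u$ with any $m>0$, $m\neq1$, and in every dimension, there are infinitely many compactly supported solutions with zero initial datum that are continuous in time with values in $L^p$, for some $p>\max\{1,m\}$. The Dirichlet problem for the fractional Laplacian obeys the same dichotomy.
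\end{abstract}

\tableofcontents

\section{Introduction}

For more than half a century the porous medium and fast diffusion equations have been basic models of nonlinear parabolic theory; see the monographs \cite{DaK,Va}. Both are instances of the filtration problem
\begin{equation}\label{P}\tag{P}
\begin{cases}
\partial_tu+\LL\varphi(u)=0 & \Omega\times(0,T),\\
u(\cdot,0)=u_0 & \Omega .
\end{cases}
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge1$, and $\varphi:\R\to\R$ is continuous and nondecreasing, with $\varphi(0)=0$. Our main concern is $\LL=-\Delta$, but the arguments cover $\LL=(-\Delta)^s$ for all $0<s\le1$. By the \emph{power case} we mean $\varphi(u)=|u|^{m-1}u$ with $m>0$.

The classical equation makes sense in distributions as soon as $u$ and $\varphi(u)$ are locally integrable. For the heat equation this generality is harmless, by Weyl's lemma. It is also harmless for the stationary problem, by Kato's inequality \cite{Ka}. The uniqueness theorems for \eqref{P}, however, ask for more. Brezis and Crandall \cite{BC} assume that the solutions are bounded, and Herrero and Pierre \cite{HP} that $\partial_tu$ is a function. Dahlberg and Kenig \cite{DK} showed that no such hypothesis is needed for nonnegative solutions in the power case $m>1$. To our knowledge it has remained open whether the extra hypotheses can be dropped for other nonlinearities, or for solutions that change sign.

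We answer both questions. The first answer is affirmative. Any two distributional solutions that are bounded from below satisfy
\[
\partial_t(u_1-u_2)_++\LL\big(\varphi(u_1)-\varphi(u_2)\big)_+\le0 ,
\]
whatever $\varphi$ is (Theorem \ref{thm:kato}). Hence a one-sided bound is enough in the theorem of Brezis and Crandall (Theorem \ref{thm:cauchy}), and nonnegative solutions of the fast diffusion equation are unique with no further condition (Corollary \ref{cor:fde}). Nonnegative weak dual solutions of the Dirichlet problem are unique as well (Theorem \ref{thm:dirichlet}).

The second answer is negative. In the power case with $m\ne1$, the zero datum has infinitely many compactly supported solutions in $C([0,\infty);L^p(\R^n))$ for every $p<p_*(m)$, where
\begin{equation}\label{eq:pstar}
p_*(m)=\sup_{k>0}\Big(\frac1{1+k}+\frac{mk^m}{1+k^m}\Big)>\max\{1,m\};
\end{equation}
see Theorem \ref{thm:wild} and Corollary \ref{cor:wild}. So the additional hypotheses of \cite{BC} and \cite{HP} cannot simply be deleted, and the theorem of \cite{DK} is false without its sign condition.

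Our starting point is the weighted space approach of D\'{\i}az, G\'omez-Castro and V\'azquez \cite{DGV} to the linear equation $(-\Delta)^su+Vu=f$. They combine very weak solutions with Kato's inequality, and show that a potential which blows up fast enough takes over the role of the boundary condition and flattens the solution. We put such a potential into the \emph{dual} problem of \eqref{P}. Given a test function $\zeta\ge0$, the choice $V=(\LL\zeta)_-/\zeta$ makes $\zeta$ a barrier, so that the dual solution is confined to $\supp\zeta$. No boundary terms appear, and the energy estimate does not depend on the diffusion coefficient. The outcome is a Kato inequality with an explicit error (Lemma \ref{lem:dual}). A one-sided bound removes the error. The counterexamples are built by concentrating on the states where the error lives, those in which $u$ and the variable standing for $\varphi(u)$ are large and of opposite signs.

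\medskip
{\sc Comment.} Proving uniqueness through a dual problem with regularized coefficient is classical; see \cite{ACP,BCP,Va}. The construction of Section \ref{sec:wild} is a convex integration with staircase laminates, a tool introduced by Faraco \cite{Fa} and developed in \cite{AFS}. Up to notation, the staircase and the function of $k$ in \eqref{eq:pstar} are those used for the stationary $p$-Laplacian by Colombo and Tione \cite{CT}; see also \cite{KMSX}. What we add there is its realization under the parabolic constraint, uniformly in time. For the Euler equations, time-uniform schemes go back to \cite{DS}. In \cite{DGV} nonlinear diffusion is mentioned in connection with the generation of semigroups, but the present question is not raised.

\section{Preliminaries}

We write $r_\pm=\max\{\pm r,0\}$. The operator $\LL=(-\Delta)^s$ has symbol $|\xi|^{2s}$, and for $s<1$
\[
\LL g(x)=c_{n,s}\,\mathrm{P.V.}\int_{\R^n}\frac{g(x)-g(y)}{|x-y|^{n+2s}}\,dy .
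\]
The semigroup $e^{-\eta\LL}$ acts by convolution with an even probability density. Therefore
\[
\LL_\eta=\eta^{-1}(I-e^{-\eta\LL}),\qquad \eta>0,
\]
is bounded on every $L^q(\R^n)$, is symmetric and nonnegative on $L^2(\R^n)$, and vanishes on constants. For $g\in C_c^\infty(\R^n)$ we have $\LL_\eta g=\eta^{-1}\int_0^\eta e^{-\tau\LL}\LL g\,d\tau$, so that
\begin{equation}\label{eq:approx}
\|\LL_\eta g\|_\infty\le\|\LL g\|_\infty,\qquad \LL_\eta g\to\LL g\ \text{ in } L^1\cap L^\infty\ \text{ as }\eta\to0 .
\end{equation}

\subsection{Distributional and very weak solutions}

Let $I$ be an interval. If $s=1$, we call $z$ \emph{admissible} on $\Omega\times I$ when $z\in L^1_{loc}(\Omega\times I)$. If $s<1$, we require $z$ to be defined on $\R^n\times I$, with $(1+|x|)^{-n-2s}z\in L^1(\R^n\times J)$ for all compact $J\subset I$. Then $\LL z$ is a distribution in $\Omega\times I$. Unless a domain is indicated, integrals in $x$ are taken over $\R^n$.

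\begin{definition}
Let $u_0\in L^1_{loc}(\Omega)$. A \emph{distributional solution} of \eqref{P} is a function $u\in L^1_{loc}(\Omega\times[0,T))$, defined for all $x\in\R^n$ if $s<1$, such that $\varphi(u)$ is admissible on $\Omega\times[0,T)$ and
\[
\int_0^T\!\!\int\big(u\,\partial_t\xi-\varphi(u)\LL\xi\big)+\int u_0\,\xi(\cdot,0)=0\qquad\forall\xi\in C_c^\infty(\Omega\times[0,T)).
\]
\end{definition}

Suppose now that $\Omega$ is bounded and of class $C^2$, and put $\delta(x)=\dist(x,\Omega^c)$. Let $G$ be the Green operator of $\LL$ with zero boundary (or exterior) condition, and let $X=G(L^\infty(\Omega))$. We use the following standard facts \cite{BCMR,RS,DGV}. The space $X$ contains $C_c^\infty(\Omega)$, its elements are continuous and $O(\delta^s)$, and $\LL$ is symmetric on $X$. The first eigenfunction $\Phi$, with eigenvalue $\lambda_1>0$, belongs to $X\cap C^\infty(\Omega)$ and satisfies $\Phi\asymp\delta^s$.

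\begin{definition}
Let $u_0\in L^1(\Omega,\delta^s)$. A \emph{very weak solution} of the Dirichlet problem is a function $u\in L^1(0,T;L^1(\Omega,\delta^s))$, extended by zero outside $\Omega$, such that $\varphi(u)\in L^1(\Omega\times(0,T))$ and, for a.e.\ $t$,
\begin{equation}\label{Pvw}\tag{P$_{\rm vw}$}
\int_\Omega u(t)\psi+\int_0^t\!\!\int_\Omega\varphi(u)\LL\psi=\int_\Omega u_0\psi\qquad\forall\psi\in X .
\end{equation}
\end{definition}

Very weak solutions are distributional solutions. The identity \eqref{Pvw} is equivalent to $Gu(t)+\int_0^t\varphi(u)=Gu_0$, which is the \emph{weak dual} formulation of \cite{BV}. Since $G$ maps $L^1(\Omega,\delta^s)$ into $L^1(\Omega)$, every nonnegative weak dual solution is a very weak solution.

\subsection{A survey on uniqueness}

For $s=1$ and general $\varphi$, uniqueness is known for bounded solutions with integrable difference \cite{BC}. It is also known for very weak solutions with $u$ and $\varphi(u)$ in $L^2$ \cite[Chapter 6]{Va}. The results of \cite{Pi} on measure data and of \cite{BCP} on growing data concern solutions that are locally bounded for $t>0$. For $m>1$, nonnegative distributional solutions are continuous \cite{DK}, which places them within that theory.

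For $0<m<1$ no growth condition at infinity is needed, provided that $\partial_tu\in L^1_{loc}$ \cite{HP}. Grillo, Muratori and Punzo \cite{GMP} replaced this hypothesis by local square integrability. For nonlocal operators the theorem of Brezis and Crandall was extended in \cite{DEJ}, again for bounded solutions. With data in $L^1(\Omega,\delta^s)$, the papers \cite{BV,BII} prove uniqueness of the \emph{minimal} weak dual solution, the one obtained by monotone approximation.

\section{Kato's inequality without time derivative}

This section is linear. The functions $w$ and $z$ will later stand for $u_1-u_2$ and $\varphi(u_1)-\varphi(u_2)$.

\subsection{A dual problem with a super-singular potential}

\begin{lemma}\label{lem:dual}
Let $0\le\zeta\in C_c^\infty(\R^n)$. Let $\theta_0\in C_c^\infty(\R^n)$ and $\theta\in C_c^\infty(\R^n\times(t_1,t_2))$ take values in $[0,1]$. There is a constant $C=C(s,\zeta,\theta_0,\theta)$ such that, for all $w,z\in C_c^\infty(\R^n\times[t_1,t_2])$,
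\begin{equation}\label{eq:quant}
\begin{split}
\int w(t_2)\theta_0\zeta+\iint z\,\theta\,(\LL\zeta)_+\le{}&\int w_+(t_1)\zeta+\iint z_+(\LL\zeta)_-\\
&+\iint(\partial_tw+\LL z)_+\,\zeta+C\Big(\iint(wz)_-\Big)^{1/2}.
\end{split}
\end{equation}
The double integrals are taken over $\R^n\times(t_1,t_2)$.
\end{lemma}

\begin{proof}
(1) \emph{The dual problem.} For $0<\eta<1$ put
\[
V=\frac{(\LL_\eta\zeta)_-}{\zeta+\eta},\qquad \MM=\LL_\eta+V,\qquad h=\theta\,(\LL_\eta\zeta)_+,\qquad a=\frac{|z|+\eta}{|w|+\eta}.
\]
The operator $\MM$ is bounded on $L^2\cap L^\infty$, and it is symmetric and nonnegative on $L^2$. The coefficient $a$ is uniformly continuous and lies between two positive constants. Let $\psi$ solve the linear ordinary differential equation
\[
\partial_t\psi=a\,(\MM\psi-h),\qquad \psi(t_2)=\theta_0\zeta,
\]
in $L^2\cap L^\infty$. For a large constant $\Lambda$ the operator $\Lambda-a\MM$ preserves order. Picard iteration then shows that the equation obeys the comparison principle in $L^\infty$, backward in time. By the choice of $V$,
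\[
\MM(\zeta+\eta)=(\LL_\eta\zeta)_+\ge h\ge0 .
\]
Hence
\begin{equation}\label{eq:barrier}
0\le\psi\le\zeta+\eta,\qquad 0\le V\psi\le(\LL_\eta\zeta)_- .
\end{equation}

(2) \emph{An energy estimate independent of $a$.} Write $\Xi=\MM\psi-h$. Since $h$ vanishes at $t_1$ and $t_2$,
\[
\iint a\,\Xi^2=\iint\partial_t\psi\,(\MM\psi-h)\le\frac12\int\theta_0\zeta\,\MM(\theta_0\zeta)+\iint\psi\,\partial_th .
\]
We have $V\zeta^2\le\zeta|\LL_\eta\zeta|$. By \eqref{eq:approx} and \eqref{eq:barrier}, the right-hand side is therefore at most a constant $C_0$ that does not depend on $w$, $z$ or $\eta$.

(3) \emph{The mismatch between $z$ and $aw$.} Let $D=(|w|+\eta)(|z|+\eta)$ and $N=\big|z(|w|+\eta)-w(|z|+\eta)\big|$. Then $N\le2D$ and $N\le2(wz)_-+\eta(|w|+|z|)$. Consequently
\begin{equation}\label{eq:mismatch}
\frac{(z-aw)^2}{a}=\frac{N^2}{D}\le4(wz)_-+2\eta(|w|+|z|).
\end{equation}

(4) \emph{Conclusion.} Put $f_\eta=\partial_tw+\LL_\eta z$. Using the symmetry of $\LL_\eta$ and the identity $\LL_\eta\psi=\Xi+h-V\psi$, we find
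\[
\frac d{dt}\int w\psi=\int\big(f_\eta\psi-zh+zV\psi-(z-aw)\Xi\big).
\]
We integrate in time and apply \eqref{eq:barrier} and the Cauchy--Schwarz inequality:
\[
\begin{split}
\int w(t_2)\theta_0\zeta+\iint zh\le{}&\int w_+(t_1)(\zeta+\eta)+\iint z_+(\LL_\eta\zeta)_-\\
&+\iint(f_\eta)_+(\zeta+\eta)+\Big(C_0\iint\frac{(z-aw)^2}a\Big)^{1/2}.
\end{split}
\]
Letting $\eta\to0$, with the help of \eqref{eq:approx} and \eqref{eq:mismatch}, we obtain \eqref{eq:quant}.
\end{proof}

\subsection{The inequality for integrable functions}

Mollification does not preserve the condition $wz\ge0$. Lemma \ref{lem:dual} shows that it suffices to preserve it approximately, in $L^1$.

\begin{proposition}\label{prop:linear}
Let $I$ be an open interval, let $w\in L^1_{loc}(\Omega\times I)$, and let $z$ be admissible. Assume that
\[
\partial_tw+\LL z\le0\ \text{ in }\mathcal D'(\Omega\times I),\qquad wz\ge0\ \text{ a.e.\ in }\Omega\times I,
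\]
and that one of the following holds in $\Omega\times I$:
\begin{enumerate}
\item[\rm(i)] $w$ and $z$ are bounded from below;
\item[\rm(ii)] $w\in L^q_{loc}$ and $z\in L^{q/(q-1)}_{loc}$ for some $1<q<\infty$.
\end{enumerate}
Then $\partial_tw_++\LL z_+\le0$ in $\mathcal D'(\Omega\times I)$. Equivalently,
\begin{equation}\label{eq:integrated}
\int w_+(t_2)\zeta+\int_{t_1}^{t_2}\!\!\int z_+\LL\zeta\le\int w_+(t_1)\zeta
\end{equation}
for all $0\le\zeta\in C_c^\infty(\Omega)$ and all Lebesgue points $t_1<t_2$ of the map $t\mapsto w(t)\in L^1_{loc}(\Omega)$.
\end{proposition}

\begin{proof}
Fix $\zeta$. Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on an open neighbourhood $O$ of $\supp\zeta$. Put $W=\chi w$ and $Z=\chi z$. In $O\times I$ we have $\partial_tW+\LL Z\le f$, where $f=0$ if $s=1$, and
\[
f(x,t)=c_{n,s}\int\frac{(1-\chi(y))\,z_+(y,t)}{|x-y|^{n+2s}}\,dy\qquad\text{if }s<1 .
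\]
In both cases $0\le f\in L^1_{loc}(O\times I)$ and $\int f\zeta=-\int(1-\chi)z_+\LL\zeta$.

Let $W_\ee,Z_\ee,f_\ee$ be mollifications in space and time with a nonnegative kernel. Along a sequence $\ee\to0$, the functions $W_\ee$ and $Z_\ee$ converge a.e., and $W_\ee(t)\to W(t)$ in $L^1$ for a.e.\ $t$. Take two such times $t_1<t_2$. For small $\ee$ we have $\partial_tW_\ee+\LL Z_\ee\le f_\ee$ on $\supp\zeta\times[t_1,t_2]$. We claim that
\begin{equation}\label{eq:fatou}
\int_{t_1}^{t_2}\!\!\int(W_\ee Z_\ee)_-\to0 .
\end{equation}
In case (ii) this is clear, because $W_\ee Z_\ee\to WZ\ge0$ in $L^1$. In case (i) we have $W_\ee,Z_\ee\ge-M$ for some $M$, and hence
\[
(W_\ee Z_\ee)_-\le M(|W_\ee|+|Z_\ee|).
\]
The right-hand side converges in $L^1$, and the left-hand side tends to zero a.e. The generalized dominated convergence theorem gives \eqref{eq:fatou}.

We apply Lemma \ref{lem:dual} to $W_\ee,Z_\ee$ and let $\ee\to0$, keeping $\theta_0$ and $\theta$ fixed. The error term disappears, so that
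\[
\int w(t_2)\theta_0\zeta+\iint\chi z\,\theta(\LL\zeta)_+\le\int w_+(t_1)\zeta+\iint\chi z_+(\LL\zeta)_--\iint(1-\chi)z_+\LL\zeta .
\]
The supremum over $\theta_0$ and $\theta$ gives \eqref{eq:integrated} for a.e.\ $t_1<t_2$. Thus the distribution $\partial_tw_++\LL z_+$ is nonpositive on products $\tau(t)\zeta(x)$ of nonnegative test functions. Mollifying with a kernel of this form, we see that it is nonpositive. This in turn implies \eqref{eq:integrated} at all Lebesgue points.
\end{proof}

\section{Solutions bounded from below}

\subsection{The local comparison inequality}

The difference of two nonnegative solutions need not be bounded on either side. We get around this by using Proposition \ref{prop:linear} twice.

\begin{theorem}\label{thm:kato}
Let $u_1,u_2$ be distributional solutions of \eqref{P} with data $u_{01},u_{02}$. Assume one of the following:
\begin{enumerate}
\item[\rm(a)] $u_1$ and $u_2$ are bounded from below in $\Omega\times(0,T)$;
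\item[\rm(b)] we are in the power case, $u_1,u_2\in L^{m+1}_{loc}(\Omega\times[0,T))$ and $u_{01}=u_{02}$.
\end{enumerate}
Then $\partial_t(u_1-u_2)_++\LL(\varphi(u_1)-\varphi(u_2))_+\le0$ in $\mathcal D'(\Omega\times(0,T))$. Moreover, for a.e.\ $t$ and all $0\le\zeta\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:kato}
\int(u_1-u_2)_+(t)\,\zeta+\int_0^t\!\!\int\big(\varphi(u_1)-\varphi(u_2)\big)_+\LL\zeta\le\int(u_{01}-u_{02})_+\,\zeta .
\end{equation}
\end{theorem}

\begin{proof}
Extend $u_i$ by $u_{0i}$ for $t<0$, and put $v_i=\varphi(u_i)\mathbf 1_{t>0}$. Then $\partial_tu_i+\LL v_i=0$ in $\Omega\times(-1,T)$. In case (b) we apply Proposition \ref{prop:linear}(ii) to $w=u_1-u_2$ and $z=v_1-v_2$, with $q=m+1$.

Consider case (a). The data are weak limits of time averages of the solutions, so they too are bounded from below. Let $k\in\mathbb N$. The pair $w=u_2-k$, $z=v_2-\varphi(k)\mathbf 1_{t>0}$ satisfies the hypotheses of Proposition \ref{prop:linear}(i). Hence
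\[
\partial_t(u_2-k)_++\LL\big[(\varphi(u_2)-\varphi(k))_+\mathbf 1_{t>0}\big]\le0 .
\]
We add this inequality to the equation satisfied by $u_1-u_2$. The result is $\partial_tw_k+\LL z_k\le0$, where
\[
w_k=u_1-\min\{u_2,k\},\qquad z_k=\big[\varphi(u_1)-\varphi(\min\{u_2,k\})\big]\mathbf 1_{t>0}.
\]
Both functions are bounded from below, and $w_kz_k\ge0$. A second application of Proposition \ref{prop:linear}(i) gives the differential inequality for $(w_k)_+$ and $(z_k)_+$, as well as \eqref{eq:integrated} with $t_1<0$. We conclude by dominated convergence as $k\to\infty$.
\end{proof}

\subsection{The Cauchy problem}

In this subsection $s=1$ and $\Omega=\R^n$. The passage from \eqref{eq:kato} to uniqueness follows Herrero and Pierre \cite{HP}.

\begin{theorem}\label{thm:cauchy}
Let $u_1,u_2$ be as in Theorem \ref{thm:kato}, with $u_{01}\le u_{02}$. If
\begin{equation}\label{eq:growth}
\liminf_{R\to\infty}\ R^{-n}\int_0^T\!\!\int_{B_R}\big(\varphi(u_1)-\varphi(u_2)\big)_+=0,
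\end{equation}
then $u_1\le u_2$ a.e. In particular, each datum has at most one distributional solution that is bounded from below and satisfies $\varphi(u)\in L^1(\R^n\times(0,T))$.
\end{theorem}

\begin{proof}
For a.e.\ $t$, inequality \eqref{eq:kato} says that the function $Y=\int_0^t(\varphi(u_1)-\varphi(u_2))_+\ge0$ satisfies
\[
\Delta Y\ge(u_1-u_2)_+(t)\ge0 .
\]
So $Y$ is subharmonic. The mean value inequality and \eqref{eq:growth} give $Y=0$, and then $(u_1-u_2)_+(t)=0$.
\end{proof}

\begin{corollary}[Fast diffusion]\label{cor:fde}
Consider the power case with $0<m<1$, and let $u_0\in L^1_{loc}(\R^n)$. There is at most one distributional solution that is bounded from below. There is also at most one in $L^{m+1}_{loc}(\R^n\times[0,T))$.
\end{corollary}

\begin{proof}
Let $u_1,u_2$ be two solutions in one of these classes. After decreasing $T$, we may assume that they are locally integrable up to $t=T$. Put $w=u_1-u_2$ and $z=\varphi(u_1)-\varphi(u_2)$, so that $z_+\le2w_+^m$.

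Take $\xi\in C_c^\infty(B_2)$ with $0\le\xi\le1$ and $\xi=1$ on $B_1$. Let $\zeta=\xi(x/R)^j$, where $j\ge2/(1-m)$ is an integer. Then $|\Delta\zeta|\le CR^{-2}\zeta^m$. By \eqref{eq:kato} and H\"older's inequality, the function $y(t)=R^{-n}\int w_+(t)\zeta$ satisfies
\[
y(t)\le CR^{-2}\int_0^Ty^m .
\]
Thus $y$ is essentially bounded, and $\|y\|_\infty\le(CTR^{-2})^{1/(1-m)}$. Since $R^{-n}\int_{B_R}z_+(t)\le Cy(t)^m$, condition \eqref{eq:growth} holds. Hence $u_1\le u_2$, and the reverse inequality follows by symmetry.
\end{proof}

\begin{remarks}
1) If $u_1,u_2$ are bounded and $u_1-u_2\in L^1$, then for every $\ee>0$ we have $|\varphi(u_1)-\varphi(u_2)|\le\ee+C_\ee|u_1-u_2|$, and \eqref{eq:growth} holds. So Theorem \ref{thm:cauchy} contains the uniqueness class of \cite{BC}.

2) Corollary \ref{cor:fde} includes the range $m<(n-2)/n$. There, nonnegative solutions can be unbounded at positive times, so uniqueness cannot be reduced to a boundedness theorem like that of \cite{DK}.
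\end{remarks}

\subsection{The Dirichlet problem with data in $L^1(\Omega,\delta^s)$}

Here $0<s\le1$, and $\Omega$ is bounded and of class $C^2$. As in \cite{DGV}, we reach the boundary with cut-offs built from the first eigenfunction.

\begin{theorem}\label{thm:dirichlet}
Let $u_1,u_2$ be nonnegative very weak solutions with data $u_{01},u_{02}\in L^1(\Omega,\delta^s)$. Then, for a.e.\ $t$,
\[
\int_\Omega(u_1-u_2)_+(t)\,\Phi+\lambda_1\int_0^t\!\!\int_\Omega\big(\varphi(u_1)-\varphi(u_2)\big)_+\Phi\le\int_\Omega(u_{01}-u_{02})_+\,\Phi .
\]
In particular, each datum has at most one nonnegative weak dual solution.
\end{theorem}

\begin{proof}
Let $\beta$ be smooth, concave and nondecreasing on $[0,\infty)$, with $\beta(r)=r$ near $0$ and $\beta\le1$. Put
\[
\beta_\eta=\eta\,\beta(\Phi/\eta),\qquad \zeta_\eta=\Phi-\beta_\eta .
\]
Then $0\le\zeta_\eta\in C_c^\infty(\Omega)$, and hence $\beta_\eta\in X$. Also $0\le\beta_\eta\le\min\{\Phi,\eta\}$. By concavity, $\LL\beta_\eta\ge\beta'(\Phi/\eta)\LL\Phi\ge0$ in $\Omega$.

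Let $z=\varphi(u_1)-\varphi(u_2)$. This function vanishes outside $\Omega$, and $z_+\le\varphi(u_1)$. Testing \eqref{Pvw} for $u_1$ with $\beta_\eta$ gives
\[
0\le\int_0^t\!\!\int_\Omega z_+\LL\beta_\eta\le\int_0^t\!\!\int_\Omega\varphi(u_1)\LL\beta_\eta\le\int_\Omega u_{01}\beta_\eta\longrightarrow0\qquad\text{as }\eta\to0 .
\]
We now take $\zeta=\zeta_\eta$ in \eqref{eq:kato}, use $\LL\zeta_\eta=\lambda_1\Phi-\LL\beta_\eta$ in $\Omega$, and let $\eta\to0$.
\end{proof}

\section{Solutions that change sign}\label{sec:wild}

\subsection{Statement and first consequences}

We consider the power case with $m\neq1$. Let $\gamma(k)$ be the expression in brackets in \eqref{eq:pstar}. Then
\[
\gamma(k)-1=\frac{mk^m}{1+k^m}-\frac k{1+k},\qquad \gamma(k)-m=\frac1{1+k}-\frac m{1+k^m}.
\]
The first quantity is positive for small $k$ if $m<1$, and the second is positive for large $k$ if $m>1$. This proves the inequality in \eqref{eq:pstar}. For example, $p_*(2)\approx2.09$.

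\begin{theorem}\label{thm:wild}
Let $0<s\le1$, $m\ne1$ and $\max\{1,m\}\le p<p_*(m)$. Let $\Omega$ be bounded and of class $C^2$, let $Q=\Omega\times(0,T)$, and let $\bar u\in C(\overline Q)$. For every $U_0\in C_c^\infty(Q)$ and every $\ee>0$ there is $u\in C([0,T];L^p(\Omega))$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $u=\bar u$ at $t=0$ and at $t=T$.
\item[\rm(ii)] For all $t\in[0,T]$ and all $\psi\in X$,
\[
\int_\Omega(u-\bar u)(t)\,\psi+\int_0^t\!\!\int_\Omega\big(\varphi(u)-\varphi(\bar u)\big)\LL\psi=0 .
\]
If $s=1$, the same holds for all $\psi\in C^2(\R^n)$.
\item[\rm(iii)] $\big|\int_0^t(\varphi(u)-\varphi(\bar u))-U_0(t)\big|\le\ee$ a.e.\ in $\Omega$, for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:wild}
Let $m$ and $p$ be as above.

{\rm(1)} Let $s=1$, let $B\subset\R^n$ be a ball, and let $0<t_1<t_2$. There are infinitely many nonzero distributional solutions $u\in C([0,\infty);L^p(\R^n))$ with $u_0=0$ and support in $\overline B\times[t_1,t_2]$. Each of them is unbounded from above and from below. More generally, any distributional solution that is continuous on $\overline B\times[t_1,t_2]$ can be modified in that cylinder in infinitely many ways, and still be a solution.

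{\rm(2)} For $0<s\le1$, the Dirichlet problem with $u_0=0$ has infinitely many very weak solutions in $C([0,T];L^p(\Omega))$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:wild} with $\ee=1/3$ and $U_0=jU_*$, where $j\in\mathbb N$ and $\|U_*\|_\infty=1$. By (iii), the resulting functions differ from $\bar u$ and from one another. With $\bar u=0$ this proves (2).

For (1) we work in $B\times(t_1,t_2)$ and set $u=\bar u$ elsewhere. By (i) and (ii), this is a solution in the whole space. Suppose that $\bar u=0$. If $u$ or $-u$ were bounded from below, Theorem \ref{thm:cauchy} would give $u=0$.
\end{proof}

\subsection{Trial pairs and elementary splittings}

We treat $u$ and $v=\varphi(u)$ as independent unknowns. A \emph{state} is a point $P=(u,v)\in\R^2$, and $K=\{v=\varphi(u)\}$ is the graph of $\varphi$. A \emph{trial pair} with \emph{primitive} $U\in C_c^\infty(Q)$ is the continuous map
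\[
P=\big(\bar u-\LL U,\ \varphi(\bar u)+\partial_tU\big):\overline Q\to\R^2 .
\]
It takes values in $K$ at $t=0$ and $t=T$. By the symmetry of $\LL$, it satisfies the identity in (ii) with $v$ in place of $\varphi(u)$. Our task is to drive trial pairs towards $K$.

Let $e=(1,0)$ or $e=(0,-1)$. Let $d_0\ge0$ and $d_1\ge1$ be continuous functions of $(x,t,P)\in\overline Q\times\R^2$, with $d_0=0$ whenever $P\in K$. The associated \emph{splitting} acts on continuous functions $F(x,t,P)$ by
\[
SF(x,t,P)=\frac{d_1}{d_0+d_1}F(x,t,P+d_0e)+\frac{d_0}{d_0+d_1}F(x,t,P-d_1e).
\]
It replaces a state by two states with the same mean, and it does nothing where $d_0=0$. The function $SF$ is again continuous.

\begin{lemma}\label{lem:split}
Let $S$ be a splitting, $P$ a trial pair, $F:\overline Q\times\R^2\to\R^\ell$ a continuous map, and $\ee>0$. There is a trial pair $P'$, whose primitive differs from that of $P$ by at most $\ee$ in the uniform norm, such that
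\[
\sup_{0\le t\le T}\Big|\int_\Omega F(x,t,P'(x,t))\,dx-\int_\Omega SF(x,t,P(x,t))\,dx\Big|\le\ee .
\]
\end{lemma}

The proof is given in Section \ref{sec:aux}. The lemma extends to any finite composition $S_1\cdots S_J$. To see this, apply it first to $S_1$ with the function $S_2\cdots S_JF$, then to $S_2$ with the function $S_3\cdots S_JF$, and so on.

\subsection{Reduction of the error}

For a state $P=(u,v)$ we write $b=\varphi^{-1}(v)$ and $P=[u,b]$. In these coordinates $K=\{u=b\}$. Let $g(r)=r+|r|^{p-1}r$, and define
\[
E_\pm(P)=\big(g(b)-g(u)\big)_\pm,\qquad d(P,P')=|g(u)-g(u')|+|g(b)-g(b')| .
\]
With $\rho(P)=\max\{|u|,|b|\}$, we have the elementary inequalities
\begin{equation}\label{eq:g}
|g(b)-g(u)|\ge c\,|b-u|\,(1+\rho)^{p-1}\ge c'\,|b-u|^p .
\end{equation}

\begin{lemma}\label{lem:stair}
There is $C=C(m,p)$ with the following property. For every trial pair $P$ and every $\ee>0$ there is a trial pair $P'$, whose primitive differs from that of $P$ by at most $\ee$, such that for all $t\in[0,T]$
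\begin{gather*}
\int_\Omega E_+(P')\le\frac14\int_\Omega E_+(P)+\ee,\qquad \int_\Omega E_-(P')\le\int_\Omega E_-(P)+\ee,\\
\int_\Omega d(P,P')\le C\int_\Omega E_+(P)+\ee .
\end{gather*}
The same statement holds with $E_+$ and $E_-$ exchanged.
\end{lemma}

\begin{proof}
The last assertion follows from the first by the symmetry $P\mapsto-P$, since $\varphi$ is odd.

(1) \emph{Parameters.} Fix $k>0$ with $\gamma(k)>p$, and put
\[
q(r)=\frac{1+k}{r+k}\cdot\frac{k^m+r^m}{r^m(1+k^m)} .
\]
Then $q(1)=1$ and $q'(1)=-\gamma(k)$. We may therefore fix $r>1$ such that $q=q(r)$ satisfies $qr^p<1$. Next we fix $L\ge2$ so large that
\begin{equation}\label{eq:L}
(kL)^m\ge2,\qquad (r-1)L\ge1,\qquad (r^m-1)(kL)^m\ge1 .
\end{equation}
Define the continuous functions $A_j(x,t)=r^{j-1}L\big(1+\rho(P(x,t))\big)$, for $j\ge1$.

(2) \emph{The splittings.} For $j=1,\dots,N$, in this order, we perform first a horizontal and then a vertical splitting. On a variable state $(\tilde u,\tilde v)=[\tilde u,\tilde b]$ they are given by
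\[
\begin{array}{lll}
e=(1,0), & d_0=(\tilde b-\tilde u)_+, & d_1=\max\{\tilde u+A_j,\,1\},\\[2pt]
e=(0,-1), & d_0=(\tilde v-\varphi(\tilde u))_+, & d_1=\max\{(kA_j)^m-\tilde v,\,1\}.
\end{array}
\]
The composition, evaluated at $(x,t,P(x,t))$, equals $\int F(x,t,\cdot)\,d\nu$ for a finitely supported probability measure $\nu=\nu_{x,t}$. By Lemma \ref{lem:split}, it suffices to choose $N=N(m,p)$ so that, at each $(x,t)$,
\begin{equation}\label{eq:pointwise}
\int E_+\,d\nu\le\tfrac14E_+(P),\qquad \int E_-\,d\nu\le E_-(P),\qquad \int d(P,\cdot)\,d\nu\le CE_+(P).
\end{equation}

(3) \emph{The staircase.} Let $P(x,t)=[u,b]$. If $b\le u$, all the splittings are trivial and \eqref{eq:pointwise} is obvious. Assume that $u<b$. By \eqref{eq:L}, on each of the states off $K$ listed below, the maximum defining $d_1$ is attained by its first entry. States on $K$ are never moved.

The first horizontal splitting produces $[b,b]\in K$ and $[-A_1,b]$. The latter has weight
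\[
\mu=\frac{b-u}{b+A_1}\le\frac{2(b-u)}{A_1}.
\]
The first vertical splitting sends it to $[-A_1,-A_1]\in K$ and to $P_1$, where we set $P_j=[-A_j,kA_j]$.

In round $j+1$, the state $P_j$ is split horizontally into $[kA_j,kA_j]\in K$ and $[-A_{j+1},kA_j]$. The latter has relative weight $(1+k)/(r+k)$. It is then split vertically into $[-A_{j+1},-A_{j+1}]\in K$ and $P_{j+1}$, and $P_{j+1}$ has relative weight $(k^m+r^m)/(r^m(1+k^m))$. So $P_j$ is reached with weight at most $\mu q^{j-1}$.

(4) \emph{Estimates.} By \eqref{eq:g} we have $\mu A_1^p\le CE_+(P)$. The only atom of $\nu$ off $K$ is $P_N$, and $E_-(P_N)=0$. Hence $\int E_-\,d\nu=0$ and
\[
\int E_+\,d\nu\le C\mu q^{N-1}A_N^p\le C(qr^p)^{N-1}E_+(P).
\]
The right-hand side is at most $\frac14E_+(P)$ if $N$ is large.

Finally, $d(P,[b,b])=E_+(P)$, and every other atom created in round $j$ lies at $d$-distance at most $CA_j^p$ from $P$. Therefore
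\[
\int d(P,\cdot)\,d\nu\le E_+(P)+C\mu A_1^p\sum_{j\ge0}(qr^p)^j\le CE_+(P).
\]
This proves \eqref{eq:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
For a trial pair $P$ put $\mathcal E(P)=\sup_t\int_\Omega(E_++E_-)(P)\,dx$. Let $P^0$ be the trial pair with primitive $U_0$, and let $M=\mathcal E(P^0)+\ee$. We apply the two versions of Lemma \ref{lem:stair} in turn, with sufficiently small tolerances. This produces trial pairs $P^j=(u_j,v_j)=[u_j,b_j]$, with primitives $U_j$, such that
\[
\mathcal E(P^j)\le2^{-j}M,\qquad \sup_t\int_\Omega d(P^j,P^{j+1})\le C2^{-j}M,\qquad \|U_{j+1}-U_j\|_\infty\le2^{-j-1}\ee .
\]
By \eqref{eq:g}, the sequences $u_j$ and $b_j$ converge in $C([0,T];L^p(\Omega))$ to the same limit $u$. Since $p\ge m$, it follows that $v_j=\varphi(b_j)\to\varphi(u)$ in $C([0,T];L^1(\Omega))$.

Properties (i) and (ii) hold for the trial pairs, with $v_j$ in place of $\varphi(u)$, and they pass to the limit. When $s=1$ the function $\LL U_j$ has compact support in $Q$, so any $\psi\in C^2(\R^n)$ is allowed. Property (iii) follows from $U_j(t)=\int_0^t(v_j-\varphi(\bar u))$ and $\|U_j-U_0\|_\infty\le\ee$.
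\end{proof}

\section{Auxiliary result. Oscillations in space and in time}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:split}]
(1) \emph{A periodic profile.} We evaluate $d_0$ and $d_1$ at $(x,t,P(x,t))$, so that they become continuous functions on $\overline Q$. Note that $d_0=0$ for $t=0$ and $t=T$. For $\sigma\in\T=\R/\mathbb Z$ define
\[
h(x,t,\sigma)=\begin{cases}d_0,&0\le\sigma<d_1/(d_0+d_1),\\ -d_1,& d_1/(d_0+d_1)\le\sigma<1 .\end{cases}
\]
This function is bounded and has zero mean in $\sigma$, and
\[
\int_\T F(x,t,P+he)\,d\sigma=SF(x,t,P).
\]
The map $(x,t)\mapsto h(x,t,\cdot)\in L^1(\T)$ is continuous on $\overline Q$ and vanishes for $t=0,T$. Hence the Fej\'er means of $h$ converge in $L^1(\T)$, uniformly in $(x,t)$. They are bounded by $\|h\|_\infty$, and their coefficients are continuous and vanish for $t=0,T$.

We multiply a Fej\'er mean by a cut-off in $x$ that equals $1$ outside a set of small measure. We then approximate its coefficients uniformly by test functions. The result is a real function
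\[
H(x,t,\sigma)=\sum_{0<|j|\le J}c_j(x,t)\,e^{2\pi ij\sigma},\qquad c_j\in C_c^\infty(Q),
\]
with $|H|\le\|h\|_\infty+1$ and with $\sup_t\int_\Omega\int_\T|H-h|$ as small as we wish. Since $F$ is bounded and uniformly continuous on compact sets, we can arrange that
\begin{equation}\label{eq:profile}
\sup_t\Big|\int_\Omega\int_\T F(x,t,P+He)\,d\sigma\,dx-\int_\Omega SF(x,t,P)\,dx\Big|\le\frac\ee2 .
\end{equation}

(2) \emph{Realization of the profile.} Let $c\in C_c^\infty(Q)$. The Fourier transform of $c$ in $x$ decreases rapidly, uniformly in $t$, and $|\omega|^{-2s}|\xi+\omega e_1|^{2s}\to1$ as $|\omega|\to\infty$. By dominated convergence,
\begin{equation}\label{eq:symbol}
|\omega|^{-2s}\LL\big(c\,e^{i\omega x_1}\big)-c\,e^{i\omega x_1}\to0\qquad\text{uniformly, as }|\omega|\to\infty .
\end{equation}
If $e=(1,0)$, we oscillate in space and put
\[
\sigma_\lambda=\lambda x_1,\qquad W_\lambda=-\sum_j|2\pi j\lambda|^{-2s}c_j\,e^{2\pi ij\sigma_\lambda}.
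\]
If $e=(0,-1)$, we oscillate much faster in time than in space and put
\[
\sigma_\lambda=\lambda x_1+\lambda^3t,\qquad W_\lambda=-\sum_j(2\pi ij\lambda^3)^{-1}c_j\,e^{2\pi ij\sigma_\lambda}.
\]
In the second case $\LL W_\lambda=O(\lambda^{2s-3})$, by \eqref{eq:symbol}. In both cases $W_\lambda\in C_c^\infty(Q)$ is real and, uniformly on $\overline Q$ as $\lambda\to\infty$,
\begin{equation}\label{eq:real}
W_\lambda\to0,\qquad (-\LL W_\lambda,\ \partial_tW_\lambda)=H(x,t,\sigma_\lambda)\,e+o(1).
\end{equation}

(3) \emph{Averaging.} For every continuous function $\Psi$ on $\overline Q\times\T$,
\[
\int_\Omega\Psi(x,t,\lambda x_1+\kappa)\,dx\to\int_\Omega\int_\T\Psi\,d\sigma\,dx\qquad\text{uniformly in }t\in[0,T],\ \kappa\in\R .
\]
Indeed, for trigonometric polynomials in $\sigma$ this is the Riemann--Lebesgue lemma applied to a compact subset of $L^1(\Omega)$, and such polynomials are dense. We take $\Psi=F(x,t,P+He)$ and let $P'=P+(-\LL W_\lambda,\partial_tW_\lambda)$. By \eqref{eq:profile} and \eqref{eq:real}, this trial pair has the required properties when $\lambda$ is large.
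\end{proof}

\section{Comments, extensions, and open problems}

\subsection{The critical integrability}
For sign-changing solutions in the power case, Kato's inequality holds in $L^{m+1}_{loc}$ by Theorem \ref{thm:kato}(b). It fails in $L^p$ for $p<p_*(m)$ by Corollary \ref{cor:wild}. We do not know what happens for $p_*(m)\le p<m+1$.

\subsection{Other nonlinearities}
For $m=1$ we have $\gamma\equiv1$, so the staircase gains nothing, as Weyl's lemma requires. It would be interesting to characterize the functions $\varphi$ for which all integrable solutions are unique, regardless of their sign.

\subsection{Measures as data}
The proof of Theorem \ref{thm:kato} uses that the initial datum is a function. We have not treated singular initial measures. For these, one would have to combine our inequality with the potential-theoretic method of \cite{Pi}.

\begin{thebibliography}{99}\small

\bibitem{ACP} D.~G. Aronson, M.~G. Crandall, L.~A. Peletier, Stabilization of solutions of a degenerate nonlinear diffusion problem, \emph{Nonlinear Anal.} 6 (1982).

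\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008).

\bibitem{BCP} Ph. B\'enilan, M.~G. Crandall, M. Pierre, Solutions of the porous medium equation in $\R^N$ under optimal conditions on initial values, \emph{Indiana Univ. Math. J.} 33 (1984).

\bibitem{BII} M. Bonforte, P. Ibarrondo, M. Ispizua, The Cauchy--Dirichlet problem for singular nonlocal diffusions on bounded domains, \emph{Discrete Contin. Dyn. Syst.} 43 (2023).

\bibitem{BV} M. Bonforte, J.~L. V\'azquez, Fractional nonlinear degenerate diffusion equations on bounded domains. Part I, \emph{Nonlinear Anal.} 131 (2016).

\bibitem{BCMR} H. Brezis, T. Cazenave, Y. Martel, A. Ramiandrisoa, Blow up for $u_t-\Delta u=g(u)$ revisited, \emph{Adv. Differential Equations} 1 (1996).

\bibitem{BC} H. Brezis, M.~G. Crandall, Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$, \emph{J. Math. Pures Appl.} 58 (1979).

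\bibitem{CT} M. Colombo, R. Tione, Non-classical solutions of the $p$-Laplace equation, \emph{J. Eur. Math. Soc.} 27 (2025).

\bibitem{DK} B.~E.~J. Dahlberg, C.~E. Kenig, Weak solutions of the porous medium equation, \emph{Trans. Amer. Math. Soc.} 336 (1993).

\bibitem{DaK} P. Daskalopoulos, C.~E. Kenig, \emph{Degenerate Diffusions}, European Mathematical Society, 2007.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010).

\bibitem{DEJ} F. del Teso, J. Endal, E.~R. Jakobsen, Uniqueness and properties of distributional solutions of nonlocal equations of porous medium type, \emph{Adv. Math.} 305 (2017).

\bibitem{DGV} J.~I. D\'{\i}az, D. G\'omez-Castro, J.~L. V\'azquez, The fractional Schr\"odinger equation with general nonnegative potentials. The weighted space approach, \emph{Nonlinear Anal.} 177 (2018).

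\bibitem{Fa} D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).

\bibitem{GMP} G. Grillo, M. Muratori, F. Punzo, Fast diffusion on noncompact manifolds: well-posedness theory and connections with semilinear elliptic equations, \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{HP} M.~A. Herrero, M. Pierre, The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$, \emph{Trans. Amer. Math. Soc.} 291 (1985).

\bibitem{Ka} T. Kato, Schr\"odinger operators with singular potentials, \emph{Israel J. Math.} 13 (1972).

\bibitem{KMSX} B. Kleiner, S. M\"uller, L. Sz\'ekelyhidi Jr., X. Xie, Rigidity of Euclidean product structure: breakdown for low Sobolev exponents, \emph{Commun. Pure Appl. Anal.} 23 (2024).

\bibitem{Pi} M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, \emph{Nonlinear Anal.} 6 (1982).

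\bibitem{RS} X. Ros-Oton, J. Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary, \emph{J. Math. Pures Appl.} 101 (2014).

\bibitem{Va} J.~L. V\'azquez, \emph{The Porous Medium Equation. Mathematical Theory}, Oxford University Press, 2007.

\end{thebibliography}

\noindent{\sc Keywords.} Filtration equation, porous medium equation, fast diffusion, very weak solutions, Kato's inequality, weighted spaces, convex integration.

\noindent{\sc Mathematics Subject Classification.} 35K65, 35K67, 35A02, 35D30, 35R11.

\end{document}
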